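\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\gap}{gap}
\newcommand{\smparagraph}[1]{\par\addvspace{0.2cm}\noindent\textbf{#1}}
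\newtcolorbox{graybox}{colback=black!8,frame hidden,enhanced,arc=0pt}
\newtcolorbox{algbox}{colback=white,colframe=black,arc=0pt,boxrule=1pt}

\title{Stochastic Weighted Matching:\\ $(1-\epsilon)$ Approximation with a Certificate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each edge of a known weighted graph $G$ is realized independently, with probability at least $p$. In the \emph{stochastic matching} problem one queries a sparse subgraph $Q$, fixed in advance, and returns the heaviest matching of realized edges in $Q$. The usual benchmark is the heaviest matching of the entire realization.

We show that one can compete with a stronger benchmark. Every weighted graph has a subgraph $Q$ of maximum degree $\poly(1/\epsilon)/p$ that gives a $(1-\epsilon)$-approximation in expectation \emph{even if all unqueried edges are handed to the benchmark for free}. The answers to one round of queries thus provide both a near-optimal matching and a proof of its quality.

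We then show that the guarantee needs very little independence. Unqueried edges may be chosen by an adversary, and among the queried edges only connected sets of $k(\epsilon)$ edges have to be independent. In particular, $k(\epsilon)$-wise independence determines the expected weight of the maximum matching of every graph up to a factor $1\pm\epsilon$.

For weighted graphs, earlier $(1-\epsilon)$-approximations [Behnezhad and Derakhshan, FOCS'20; Derakhshan, Ghasemi, and Yu, 2026] use the usual benchmark and full independence, and their degree bounds are not polynomial in $1/\epsilon$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

An instance of \emph{stochastic weighted matching} consists of a simple $n$-vertex graph $G=(V,E)$, weights $w_e>0$, and probabilities $p_e\in(0,1]$. We put $p=\min_e p_e$. The \emph{realization} $\mc G$ contains each edge $e$ independently with probability $p_e$. An algorithm commits to a set of queries $Q\subseteq E$ and then learns which of them are realized. At that point it knows two graphs,
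\[
\mc Q:=Q\cap\mc G\qquad\text{and}\qquad \mc Q^+:=\mc Q\cup(E\setminus Q).
\]
These are the smallest and the largest realization consistent with the answers. If $\mu(\cdot)$ is the weight of a maximum weight matching, then always
\[
\mu(\mc Q)\le\mu(\mc G)\le\mu(\mc Q^+).
\]
The classical goal is a bounded-degree $Q$ for which the first inequality is nearly tight in expectation. We ask for both to be nearly tight, and call $\mu(\mc Q^+)$ the \emph{optimistic benchmark}.

\smparagraph{Applications.} The problem was introduced by Blum et al.~\cite{blum} to model compatibility tests in kidney exchange. The classical guarantee says that the skipped tests were unnecessary provided that the probabilistic model is right about all of them. The optimistic benchmark replaces this by a statement that can be checked: after the tests, one computes $\mu(\mc Q^+)-\mu(\mc Q)$ and knows that no further testing can gain more. Adaptive algorithms work with this quantity, since they repeatedly query a maximum matching of the current optimistic graph~\cite{AKL16,BR18,YM18}. Our question is whether one round can make it small.

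\smparagraph{Known bounds.} Table~\ref{table} lists the closest results. For unweighted graphs, a $(1-\epsilon)$-approximation was first obtained in~\cite{BDH20}. Its degree was improved in~\cite{ABGR25} and recently made $\poly(1/\epsilon)/p$ by Behnezhad~\cite{Beh26}. For weighted graphs, the first $(1-\epsilon)$-approximation is due to Behnezhad and Derakhshan~\cite{BD20}. Derakhshan, Ghasemi, and Yu~\cite{DGY26} reduced the degree to $C_\epsilon/p$, with a rapidly growing $C_\epsilon$.

All of these results use the benchmark $\mu(\mc G)$ and assume full independence. Some assumption on correlations is needed: examples built from Ruzsa--Szemer\'edi graphs show that $2/3$ cannot be beaten when a small number of edges may be correlated arbitrarily~\cite{BBD22}.

The optimistic benchmark is implicit in work on stochastic vertex cover, where the output has to cover all unqueried edges. For unweighted \emph{bipartite} graphs, K\H{o}nig's theorem turns the $(1+\epsilon)$-approximations of~\cite{BBD22,vdB26} into upper bounds on $\E[\mu(\mc Q^+)]$. This argument does not apply to edge weights or to general graphs.

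\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
 & Reference & Approx. & Degree of $Q$ & Benchmark\\ \hline
Unweighted & \cite{AB19} & $2/3-\epsilon$ & $O_{\epsilon,p}(1)$ & $\mu(\mc G)$\\
 & \cite{BDH20} & $1-\epsilon$ & quasipolynomial in $1/p$ & $\mu(\mc G)$\\
 & \cite{ABGR25} & $1-\epsilon$ & $(1/p)^{O_\epsilon(1)}$ & $\mu(\mc G)$\\
 & \cite{Beh26} & $1-\epsilon$ & $O(\epsilon^{-2}/p+\epsilon^{-3})$ & $\mu(\mc G)$\\ \hline
Weighted & \cite{BD20} & $1-\epsilon$ & $O_{\epsilon,p}(1)$ & $\mu(\mc G)$\\
 & \cite{DS} & $0.68$ & $O(1/p)$ & $\mu(\mc G)$\\
 & \cite{DGY26} & $1-\epsilon$ & $O_\epsilon(1/p)$ & $\mu(\mc G)$\\
 & \textbf{This work} & $1-\epsilon$ & $\poly(1/\epsilon)/p$ & $\mu(\mc Q^+)$\\ \hline
\end{tabular}
\caption{Non-adaptive stochastic matching in general graphs.}\label{table}
\end{table}

\smparagraph{Our contribution.} We prove the following.

\begin{graybox}
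\begin{theorem}[Main result]\label{thm:main}
For every instance and every $\epsilon\in(0,1)$ there is a subgraph $Q$ such that
\[
\E[\mu(\mc Q)]\ge(1-\epsilon)\,\E[\mu(\mc Q^+)],
\]
and $\sum_{e\in Q,\,e\ni v}p_e=O(\epsilon^{-23})$ for each vertex $v$. In particular, $Q$ has maximum degree $O(\epsilon^{-23}/p)$. A randomized algorithm finds such a $Q$ with high probability in time $\poly(n,1/\epsilon)$.
\end{theorem}
\end{graybox}

Theorem~\ref{thm:main} already makes no use of the unqueried edges. The next result removes most of the assumptions on the queried ones.

\begin{definition}\label{def:local}
A random set $X\subseteq Q$ is \emph{$k$-locally independent} if $\Pr[S\subseteq X]=\prod_{e\in S}p_e$ for every \emph{connected} set $S\subseteq Q$ of at most $k$ edges.
\end{definition}

This is weaker than $k$-wise independence. For instance, it allows distant edges to be perfectly correlated. Throughout, $\opt:=\E[\mu(\mc G)]$ refers to the independent realization.

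\begin{graybox}
\begin{theorem}\label{thm:local}
There is $k=k(\epsilon)$, independent of the graph, the weights and the probabilities, for which the subgraph $Q$ of Theorem~\ref{thm:main} also has the following property. For every $k$-locally independent $X\subseteq Q$,
\[
(1-\epsilon/2)\,\opt\le\E[\mu(X)]\le\E[\mu(X\cup(E\setminus Q))]\le(1+\epsilon/2)\,\opt .
\]
\end{theorem}
\end{graybox}

\begin{corollary}\label{cor:kwise}
Let $\mc H$ be any $k(\epsilon)$-wise independent random subgraph of $G$ with marginals $p_e$. Then $\E[\mu(\mc H)]=(1\pm\epsilon)\opt$ and $\E[\mu(Q\cap\mc H)]\ge(1-\epsilon)\E[\mu(\mc H)]$. The same $Q$ works for all such $\mc H$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:local} to $X=Q\cap\mc H$, and use $X\subseteq\mc H\subseteq X\cup(E\setminus Q)$.
\end{proof}

Thus the Ruzsa--Szemer\'edi obstruction can only arise from correlations among constantly many nearby edges, however dense $G$ is.

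\begin{remark}
Degree $\Omega(1/(\epsilon p))$ is necessary even for the classical benchmark~\cite{Beh26}, so the dependence on $p$ is optimal. The dependence on $\epsilon$ is not: we did not optimize the exponent $23$, and for unweighted graphs and the classical benchmark the bound of~\cite{Beh26} is better. Our $k(\epsilon)$ is doubly exponential in $\poly(1/\epsilon)$, whereas Section~\ref{sec:lower} shows only that $k=\Omega(\log(1/\epsilon))$ is necessary. We leave both gaps open.
\end{remark}

\section{Technical Overview \& the Challenge with Unqueried Edges}\label{sec:overview}

The recent $(1-\epsilon)$-approximations analyze the sampling algorithm of~\cite{BFHR19}, which queries the maximum matchings of a few simulated realizations. They start from the optimum of $\mc G$ and show that its rarely used edges have substitutes in $Q$. This gives no handle on $\mc Q^+$, whose optimum itself depends on $Q$. We work on the dual side instead.

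\smparagraph{Challenge 1: Bounding what the unqueried edges can contribute.} We give every vertex a deterministic price $y_v\ge0$ and query all edges $uv$ with $w_{uv}>y_u+y_v$. The unqueried edges are then paid for by the prices. Hence $\mu(\mc Q^+)$ is at most $\sum_v y_v$ plus the best matching of $\mc Q$ under the reduced weights $w_{uv}-y_u-y_v$.

We choose the prices by minimizing this bound plus a small penalty for each query. At the minimum, the expected degree in $\mc Q$ of a vertex with a positive price is proportional to the probability that the reduced matching leaves it free. This bounds the degrees. It also supplies exactly enough queried edges to match the free vertices, and so to earn the prices back.

The last step requires the events ``$v$ is free'' to be nearly uncorrelated. We obtain this from the random perturbation and martingale argument of Behnezhad~\cite{Beh26}, whose calibration of vertex offsets is also the model for our price updates. Minimizing over a deterministic part of a dual solution is in the spirit of the vertex cover algorithm of~\cite{vdB26}. Filling free vertices by a fractional matching follows~\cite{BFHR19,BDH20,BD20}.

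\smparagraph{Challenge 2: Arbitrary weights.} The covariance bound holds only in total over all pairs of vertices, which suffices only when the weights have a bounded ratio. We therefore price overlapping windows of weights separately. An additive form of the matching composition lemma of Bernstein et al.~\cite{BCDLST} combines the windows, and a second set of prices restores the degree bound.

\smparagraph{Challenge 3: Correlations.} Once the prices are fixed, our lower and upper bounds are both built from matching weights in graphs of bounded expected degree. The dense part of $G$ has disappeared from them. Such quantities are approximated by local algorithms, and inclusion--exclusion shows that a local algorithm cannot tell local independence from full independence.

\section{Basic Definitions and The Algorithm}\label{sec:setup}

\subsection{General Notation}

We identify subgraphs with their edge sets. For a vector $z$ on the edges we write $z_v=\sum_{e\ni v}z_e$. The \emph{load} of an edge set $F$ is $\max_v\sum_{e\in F,\,e\ni v}p_e$, and its \emph{volume} is $P(F)=\sum_{e\in F}p_ew_e$. For prices $y\in\mathbb R^V_{\ge0}$, let $|y|=\sum_vy_v$, and let $\mu_y(H)$ be the maximum of $\sum_{uv\in M}(w_{uv}-y_u-y_v)$ over matchings $M\subseteq H$. Clearly
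\begin{equation}\label{eq:dual}
\mu(H)\le|y|+\mu_y(H).
\end{equation}

\begin{observation}\label{obs:volume}
If $F$ has load at most $\Delta$, where $\Delta\ge1$, then $P(F)\le8\Delta\,\E[\mu(F\cap\mc G)]$.
\end{observation}
\begin{proof}
Keep each realized edge of $F$ with probability $1/(4\Delta)$. Given that $e$ is kept, the expected number of kept edges adjacent to it is at most $1/2$. So the isolated kept edges form a matching of expected weight at least $P(F)/(8\Delta)$.
\end{proof}

We use two classical facts.

\begin{proposition}[Beck and Fiala~\cite{BF81}]\label{prop:BF}
If every column of a real matrix $A$ has $\ell_1$-norm at most $t$, then each $\theta\in[0,1]^m$ can be rounded in polynomial time to some $\theta'\in\{0,1\}^m$ that agrees with $\theta$ on its integral coordinates and satisfies $\|A(\theta'-\theta)\|_\infty\le t$.
\end{proposition}

\begin{proposition}\label{prop:round}
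Let $z$ be a vector on the edges of a simple graph with $0\le z_e\le\kappa$ for all $e$ and $z_v\le1$ for all $v$. Then its support contains a matching of weight at least $(1-\kappa)\sum_ew_ez_e$.
\end{proposition}
\begin{proof}
An odd set of $s$ vertices spans $z$-mass at most $\min\{s/2,\kappa s(s-1)/2\}$. Whether $s\le1/\kappa$ or $s>1/\kappa$, this is at most $(s-1)/2$ after multiplying by $1-\kappa$. By Edmonds' theorem~\cite{Edm65}, $(1-\kappa)z$ lies in the matching polytope.
\end{proof}

\subsection{The Perturbed Matching}\label{sec:perturbed}

Suppose for now that all weights lie in $[1,W]$. Fix $0<\delta\le1/(100W)$ and put $\eta=\delta^7$.

Let $\mc G'$ contain each edge independently with probability $(1-\delta)p_e$, and let $\xi_v$ be independent and uniform in $[0,\delta]$. Given prices $y$, let $M=M(y)$ be a matching of $\mc G'$ that maximizes the \emph{score}
\[
w(M)-\sum_{v\in V(M)}(y_v+\xi_v).
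\]
Almost surely all maximizers cover the same vertices. Let $g(y)$ be the expected maximum score. Let $X_v$ indicate that $v$ is not covered by $M$, and put $a_v=a_v(y)=\E[X_v]$. For an edge $e=uv$ and for a vertex $v$, define
\[
\theta_e(y)=\min\Big\{1,\max\Big\{0,\,1+\frac{w_e-y_u-y_v}{\delta}\Big\}\Big\},
\qquad
h_v(y)=a_v(y)-\eta\sum_{e\ni v}p_e\theta_e(y).
\]

\subsection{The Algorithm}

The first algorithm handles weights in $[1,W]$.

\begin{algbox}
\textbf{Algorithm 1.} $\mathsf{Balance}(G,\delta)$
\begin{enumerate}[itemsep=0pt]
\item Set $y\gets0$ and $\sigma\gets\eta\delta/(2n)$.
\item Compute estimates $\hat h_v$ with $|\hat h_v-h_v(y)|\le\eta/4$ for all $v$.
\item If some $v$ has $\hat h_v<-\eta$, increase $y_v$ by $\sigma$ and go to Step 2.
\item If some $v$ has $\hat h_v>\eta$ and $y_v>0$, decrease $y_v$ by $\sigma$ and go to Step 2.
\item Round $\theta(y)$ to $\theta'\in\{0,1\}^E$ so that $|\sum_{e\ni v}p_e(\theta'_e-\theta_e)|\le2$ for all $v$ (Proposition~\ref{prop:BF}). Return $y$ and $F=\{e:\theta'_e=1\}$.
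\end{enumerate}
\end{algbox}

For general weights we use the parameters
\begin{equation}\label{eq:params}
\beta=\frac{\epsilon}{100},\quad W=\frac2{\beta^2},\quad K=4\log_2\frac1\beta+8,\quad \delta=\frac{\beta}{WK},\quad \Delta=\frac2{\delta^7},\quad \gamma=\frac{\beta}{16\Delta K^2}.
\end{equation}
For an integer $j$, \emph{class} $j$ is the interval $[2^j,2^{j+1})$ and \emph{window} $j$ is the interval $[\beta2^j,2^{j+1}/\beta)$. We write $H[j]$ for the edges of $H$ whose weights lie in window $j$. Let $J$ be the set of classes that contain the weight of some edge of $G$.

\begin{algbox}
\textbf{Algorithm 2.} $\mathsf{Sparsify}(G,\epsilon)$
\begin{enumerate}[itemsep=0pt]
\item For each $j\in J$, run $\mathsf{Balance}(G[j],\delta)$ with the weights divided by $\beta2^j$. Let $F_j$ be the resulting edge set and $y^j$ the resulting prices, scaled back.
\item Set $F^*\gets\bigcup_jF_j$ and $\pi_v\gets\gamma\sum_{e\in F^*,\,e\ni v}p_ew_e$ for all $v$.
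\item Return $Q=\{uv\in F^*: w_{uv}>\max\{\pi_u,\pi_v\}\}$.
\end{enumerate}
\end{algbox}

\begin{lemma}\label{lem:balance}
Algorithm 1 stops after $\poly(n,W,1/\delta)$ updates. Let $f_e=\eta p_e$ for $e\in F$ and $f_e=0$ otherwise. The output satisfies:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item Every edge $uv\notin F$ has $w_{uv}<y_u+y_v$, and every edge $uv\in F$ has $y_u+y_v\le(1+\delta)w_{uv}$.
\item Every vertex has $f_v\le a_v+4\eta$. In particular, $F$ has load at most $2/\eta$.
\item Every vertex with $y_v>0$ has $f_v\ge a_v-4\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi(t)=\int_{-\infty}^t\min\{1,\max\{0,1+s/\delta\}\}\,ds$, and consider the potential
\[
\Phi(y)=|y|+g(y)+\eta\sum_{uv\in E}p_{uv}\,\psi(w_{uv}-y_u-y_v).
\]
The prices are always nonnegative multiples of $\sigma$, so $\Phi\ge0$. Also $\Phi(0)\le2n^2W$.

Fix a vertex $v$, and condition on $\mc G'$ and on all perturbations except $\xi_v$. The maximum score has the form $\max\{A-y_v-\xi_v,B\}$, where $A$ and $B$ do not depend on $y_v$ or $\xi_v$, and $A=-\infty$ if no matching covers $v$. The vertex is covered exactly when $\xi_v<A-B-y_v$. It follows that $\partial g/\partial y_v=a_v-1$ and that $a_v$ is $(1/\delta)$-Lipschitz in $y_v$. Hence $\partial\Phi/\partial y_v=h_v$, and $h_v$ is $L$-Lipschitz in $y_v$ with $L=2n/\delta=\eta/\sigma$.

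Each update moves $y_v$ against the sign of $h_v$ at a point where $|h_v|\ge3\eta/4$. It therefore lowers $\Phi$ by at least $3\eta\sigma/4-L\sigma^2/2=\eta\sigma/4$. This bounds the number of updates.

At the end, $h_v\ge-5\eta/4$ for all $v$, and $h_v\le5\eta/4$ whenever $y_v>0$. Rounding changes $\eta\sum_{e\ni v}p_e\theta_e$ by at most $2\eta$, which gives (b) and (c). For (a), an edge $e=uv$ outside $F$ has $\theta_e<1$. An edge in $F$ has $\theta_e>0$, so $y_u+y_v<w_e+\delta\le(1+\delta)w_e$.
\end{proof}

\begin{lemma}\label{lem:degree}
The output $Q$ of Algorithm 2 has load $O(\epsilon^{-23})$. The algorithm can be run in time $\poly(n,1/\epsilon)$, succeeding with high probability.
\end{lemma}
\begin{proof}
Each edge $e\in Q$ at $v$ has $w_e>\pi_v$. So the sum of $p_e$ over these edges is at most $1/\gamma=O(K^9\beta^{-22})=O(\epsilon^{-23})$. There are at most $|E|$ calls to Algorithm 1. By Hoeffding's inequality, polynomially many samples of $M(y)$ give all the required estimates with high probability, and each sample is one maximum weight matching computation.
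\end{proof}

From now on we assume that all estimates were accurate, and treat the outputs as fixed.

\section{The Analysis}\label{sec:analysis}

In Sections~\ref{sec:cov}--\ref{sec:earn} the weights lie in $[1,W]$, the pair $(y,F)$ is the output of Algorithm 1, and $M=M(y)$. The goal there is to show that the bound~\eqref{eq:dual} is nearly attained inside $F$.

\begin{lemma}\label{lem:bounded}
$|y|+\E[\mu_y(F\cap\mc G)]\le(1+21\delta W)\,\E[\mu(F\cap\mc G)]$.
\end{lemma}

Note that $M\subseteq F$, because by Lemma~\ref{lem:balance}(a) each edge outside $F$ contributes negatively to the score.

\subsection{The Free Vertices Are Nearly Uncorrelated}\label{sec:cov}

The following is the covariance argument of~\cite{Beh26}, which is stated there for vertex weights. We check that it survives the addition of edge weights.

\begin{claim}\label{cl:cov}
$\sum_{u,v\in V}|\Cov(X_u,X_v)|\le16\,\E|M|$.
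\end{claim}
\begin{proof}
Fix a vertex $i$. Let $M^-$ maximize the score in $\mc G'-i$, and let $T$ be the set that it covers. Consider a component of $M\triangle M^-$ that avoids $i$. It can be switched in either matching, with opposite effects on the score, so both effects are zero. Switching it in $M$ gives another maximizer, and hence does not change the covered set. A component that contains $i$ is a path starting at $i$, and it exists only if $M$ covers $i$. Therefore $V(M)=T$ if $i\notin V(M)$, and otherwise $V(M)=T\triangle\{i,i'\}$ for some vertex $i'$.

Assign each edge to one of its endpoints. Let the block $B_i$ consist of $\xi_i$ and the states in $\mc G'$ of the edges assigned to $i$. The blocks are independent, and $T$ does not depend on $B_i$. If $X^{(i)}$ is the vector $X=(X_v)_v$ after resampling $B_i$, then $\|X-X^{(i)}\|_1\le2$. Moreover, the two vectors are equal unless $i$ is covered in one of the two outcomes.

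Order the vertices as $1,\dots,n$. The Doob martingale differences of $X$ are $D_i=\E[X-X^{(i)}\mid B_1,\dots,B_i]$. They satisfy $\|D_i\|_1\le2$ and $\E\|D_i\|_1\le4(1-a_i)$. By orthogonality, $\Cov(X_u,X_v)=\sum_i\E[D_{i,u}D_{i,v}]$. Thus
\[
\sum_{u,v}|\Cov(X_u,X_v)|\le\sum_i\E\|D_i\|_1^2\le8\sum_i(1-a_i)=16\,\E|M|.\qedhere
\]
\end{proof}

\subsection{Construction of a Fractional Matching on the Free Vertices}\label{sec:fill}

Define
\[
S=\E[w(M)]+\sum_ew_ef_e\qquad\text{and}\qquad N=\E|M|+\sum_ef_e .
\]
Since all weights are at least $1$, we have $N\le S$.

\begin{claim}\label{cl:fill}
$\E[\mu(F\cap\mc G)]\ge(1-12\delta W)\,S$.
\end{claim}
\begin{proof}
Let $\mc G''$ contain each edge with probability $\delta p_e$, independently of everything else. An edge lies in $\mc G'\cup\mc G''$ with probability at most $p_e$, so we may couple the graphs so that $\mc G'\cup\mc G''\subseteq\mc G$. We extend $M$ by edges of $F\cap\mc G''$.

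\smparagraph{The construction.} Call $v$ \emph{busy} if $a_v<\delta$. Since $\sum_v(1-a_v)=2\E|M|$, there are at most $4\E|M|$ busy vertices. Each has $f_v\le2\delta$ by Lemma~\ref{lem:balance}(b). Let $F_0$ be the set of edges in $F$ with no busy endpoint. Then $F\setminus F_0$ has $f$-mass at most $8\delta N$. For $e=uv\in F_0$ set
\[
z_e=\frac{\eta}{\delta}\cdot\one(e\in\mc G'')\cdot\frac{X_uX_v}{a_ua_v},
\]
and set $z_e=0$ on all other edges. Then $z_e\le\eta/\delta^3=\delta^4$, and $z$ is supported on edges of $F\cap\mc G''$ that are disjoint from $M$.

\smparagraph{Its weight.} For $e=uv\in F_0$ we have
\[
\E[z_e]=f_e\Big(1+\frac{\Cov(X_u,X_v)}{a_ua_v}\Big)\ge f_e-\delta^5|\Cov(X_u,X_v)|.
\]
By Claim~\ref{cl:cov},
\begin{equation}\label{eq:zweight}
\E\Big[\sum_ew_ez_e\Big]\ge\sum_ew_ef_e-(8\delta+16\delta^5)WN .
\end{equation}

\smparagraph{Its vertex constraints.} Let $v$ be a vertex that is not busy, and put
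\[
L_v=\sum_{u:\,uv\in F_0}\frac\eta\delta\,\one(uv\in\mc G'')\frac{X_u}{a_u}.
\]
Then $z_v\le L_v/a_v$. Also $\E[L_v]\le f_v\le(1+\delta)a_v$, because $4\eta\le\delta a_v$. Conditioning on $X$ and using the law of total variance,
\[
\Var(L_v)\le\frac{\eta}{\delta^3}f_v+\frac1{\delta^2}\sum_{u,u'}f_{uv}f_{u'v}|\Cov(X_u,X_{u'})|.
\]
For fixed $u$ and $u'$ we have $\sum_vf_{uv}f_{u'v}\le\eta f_u\le2\eta$. Claim~\ref{cl:cov} now gives
\[
\sum_v\Var(L_v)\le2\delta^4\sum_ef_e+32\delta^5\,\E|M|\le2\delta^4N,
\]
where $v$ ranges over the vertices that are not busy. The inequality $(r-b)_+\le r^2/(4b)$, valid for $b>0$, yields
\[
(z_v-1-2\delta)_+\le\frac{(L_v-\E[L_v]-\delta a_v)_+}{a_v}\le\frac{(L_v-\E[L_v])^2}{4\delta^3}.
\]
Hence $\E\sum_v(z_v-1-2\delta)_+\le\delta N/2$.

\smparagraph{Rounding.} Go through the vertices, lowering the incident values until $z_v\le1+2\delta$. This costs at most $\delta WN/2$ in expected weight. Divide by $1+2\delta$ and apply Proposition~\ref{prop:round}. We obtain a matching that can be added to $M$, and these two steps retain a fraction $(1-\delta^4)/(1+2\delta)\ge1-3\delta$ of the weight. With~\eqref{eq:zweight},
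\[
\E[\mu(F\cap\mc G)]\ge\E[w(M)]+(1-3\delta)\sum_ew_ef_e-9\delta WN\ge(1-12\delta W)S.\qedhere
\]
\end{proof}

\subsection{Earning Back the Prices}\label{sec:earn}

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
Write $U=|y|+\E[\mu_y(F\cap\mc G)]$ and $A=\E[\mu(F\cap\mc G)]$. The graph $\mc G'$ is distributed as $\mc G$ with each edge dropped independently with probability $\delta$. Hence
\[
(1-\delta)\,\E[\mu_y(F\cap\mc G)]\le\E[\mu_y(F\cap\mc G')].
\]
A matching that attains $\mu_y(F\cap\mc G')$ has at most $\mu(F\cap\mc G')$ edges, and the perturbations lower its score by at most $2\delta$ per edge. So $\E[\mu_y(F\cap\mc G')]\le g(y)+2\delta A$. Also $g(y)\le\E[w(M)]-\sum_vy_v(1-a_v)$. Together,
\[
(1-\delta)U\le\E[w(M)]+\sum_vy_va_v+2\delta A .
\]
By Lemma~\ref{lem:balance}(c) and then (a),
\[
\sum_vy_va_v\le\sum_{uv\in F}f_{uv}(y_u+y_v)+4\eta|y|\le(1+\delta)\sum_ew_ef_e+\delta U.
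\]
Therefore $(1-2\delta)U\le(1+\delta)S+2\delta A$. Since $\delta W\le1/100$, Claim~\ref{cl:fill} gives $S\le(1+14\delta W)A$. Thus $(1-2\delta)U\le(1+18\delta W)A$, and so $U\le(1+21\delta W)A$.
\end{proof}

\subsection{Combining the Windows}\label{sec:windows}

We return to arbitrary weights and the parameters~\eqref{eq:params}. The next lemma is deterministic. Its second part is an additive version of the matching composition lemma of~\cite{BCDLST}, and uses the same idea of cutting alternating paths.

\begin{lemma}\label{lem:compose}
For all graphs $H\subseteq H^+\subseteq G$,
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item $\sum_{j\in J}\mu(H^+[j])\le K\mu(H^+)$;
\item $(1-16\beta)\,\mu(H^+)\le\mu(H)+\sum_{j\in J}\big(\mu(H^+[j])-\mu(H[j])\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu(t)$ be the largest size of a matching among the edges of $H^+$ of weight at least $t$. For every $t$, the greedy matching of $H^+$ has at least $\nu(t)/2$ such edges. So $\int_0^\infty\nu(t)\,dt\le2\mu(H^+)$. As $\nu$ is nonincreasing, $t\nu(t)\le2\int_{t/2}^t\nu$. Hence, for every $c>0$,
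\begin{equation}\label{eq:geom}
\sum_{j\in\mathbb Z}c2^j\,\nu(c2^j)\le4\mu(H^+).
\end{equation}

(a) The weight $\mu(H^+[j])$ is at most $\beta2^j\nu(\beta2^j)$ plus the integral of $\nu$ over window $j$. Each point lies in at most $2\log_2(1/\beta)+2$ windows. Summing over $j$ and using~\eqref{eq:geom} gives the bound.

(b) Start with a maximum weight matching $B$ of $H^+$, and process the classes $j\in J$ in any order. For class $j$, let $C$ be a maximum weight matching of $H[j]$. Call an edge of $B\setminus C$ a \emph{target} if its weight is in class $j$. Call it \emph{heavy} or \emph{light} if its weight is respectively above or below window $j$.

Along each path or cycle of $B\triangle C$, list the edges of these three kinds in order. Whenever a target and a heavy edge are consecutive in the list, mark the target. Whenever a target and a light edge are consecutive, mark the light edge. Delete all marked edges from $B$. Each heavy edge accounts for at most two marks, and so does each target. The weight lost is therefore at most
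\begin{equation}\label{eq:cutloss}
2\cdot2^{j+1}\,\nu(2^{j+1}/\beta)+2\cdot\beta2^j\,\nu(2^j).
\end{equation}

Now no component of $B\triangle C$ contains both a target and an edge outside window $j$. Otherwise it would contain such a pair that was consecutive in the list, and one member of that pair has been deleted. Switch in $B$ all components that contain a target, and let $x$ be the resulting loss in weight. Switching the same components in $C$ gives a matching of $H^+[j]$ of weight $w(C)+x$. Thus $x\le\mu(H^+[j])-\mu(H[j])$.

After this step, all edges of $B$ in class $j$ belong to $H$. Only edges of $H$ are ever added, so in the end $B\subseteq H$. By~\eqref{eq:geom}, the losses~\eqref{eq:cutloss} sum to at most $16\beta\mu(H^+)$.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

Let $Q$ be the output of Algorithm 2, and let $Z=F^*\setminus Q$ be the edges discarded in its last step. Each $F_j$ has load at most $\Delta$. Observation~\ref{obs:volume} and Lemma~\ref{lem:compose}(a) give
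\begin{equation}\label{eq:vol}
P(F^*)\le\sum_{j}P(F_j)\le8\Delta\sum_j\E[\mu(\mc G[j])]\le8\Delta K\,\opt .
\end{equation}
Each edge of $Z$ weighs at most $\pi_v$ for one of its endpoints $v$. Therefore
\begin{equation}\label{eq:Z}
\mu(Z)\le\sum_v\pi_v=2\gamma P(F^*)\le\frac{\beta}{K}\,\opt .
\end{equation}
For $X\subseteq Q$, write $X^+=X\cup(E\setminus Q)$ and
\[
\gap(X)=\sum_{j\in J}\Big(|y^j|+\mu_{y^j}(X\cap F_j)-\mu(X\cap F_j)\Big).
\]

\begin{claim}\label{cl:pointwise}
Every $X\subseteq Q$ satisfies $(1-16\beta)\,\mu(X^+)\le\mu(X)+\gap(X)+\beta\,\opt$.
\end{claim}
\begin{proof}
Let $H^+=X^+\setminus Z=X\cup(E\setminus F^*)$. By Lemma~\ref{lem:balance}(a), an edge of $H^+[j]$ with positive reduced weight under $y^j$ lies in $F_j$, and hence in $X\cap F_j$. So~\eqref{eq:dual} gives $\mu(H^+[j])\le|y^j|+\mu_{y^j}(X\cap F_j)$. Also $\mu(X[j])\ge\mu(X\cap F_j)$. Apply Lemma~\ref{lem:compose}(b) with $H=X$, and then use $\mu(X^+)\le\mu(H^+)+\mu(Z)$ and~\eqref{eq:Z}.
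\end{proof}

\begin{claim}\label{cl:gap}
$\E[\gap(\mc Q)]\le22\beta\,\opt$.
\end{claim}
\begin{proof}
Since $\mc Q\cap F_j=(\mc G\cap F_j)\setminus Z$, we have
\[
\mu_{y^j}(\mc Q\cap F_j)\le\mu_{y^j}(\mc G\cap F_j)\qquad\text{and}\qquad\mu(\mc Q\cap F_j)\ge\mu(\mc G\cap F_j)-\mu(Z[j]).
\]
By Lemma~\ref{lem:bounded}, the $j$th term of $\gap(\mc Q)$ has expectation at most $21\delta W\,\E[\mu(\mc G[j])]+\mu(Z[j])$. By Lemma~\ref{lem:compose}(a) and~\eqref{eq:Z}, these bounds sum to at most $21\delta WK\,\opt+K\mu(Z)\le22\beta\,\opt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The load and the running time are given by Lemma~\ref{lem:degree}. Claims~\ref{cl:pointwise} and~\ref{cl:gap}, together with $\opt\le\E[\mu(\mc Q^+)]$, give
\begin{equation}\label{eq:final}
\E[\mu(\mc Q)]\ge(1-39\beta)\,\E[\mu(\mc Q^+)].\qedhere
\end{equation}
\end{proof}

For Theorem~\ref{thm:local} we need one more lemma, which is proved in Section~\ref{sec:local}.

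\begin{lemma}[Local independence lemma]\label{lem:transfer}
For all $\Lambda\ge1$ and $\zeta\in(0,1)$ there is $k\le\exp(\exp(\poly(\Lambda/\zeta)))$ with the following property. Let $F$ be an edge set of load at most $\Lambda$, with arbitrary nonnegative weights. Then any two $k$-locally independent sets $X,X'\subseteq F$ satisfy
\[
\big|\E[\mu(X)]-\E[\mu(X')]\big|\le\zeta P(F).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $k$ from Lemma~\ref{lem:transfer} with $\Lambda=1/\gamma$ and $\zeta=\beta/(16\Delta K)$. Both $X$ and $\mc Q$ are $k$-locally independent, and so are their restrictions to any subset of $Q$.

Apply the lemma to $Q$ with the weights $w$. Also apply it to each $Q\cap F_j$, once with the weights $w$ and once with the smaller weights $(w_{uv}-y^j_u-y^j_v)_+$. By~\eqref{eq:vol},
\[
\big|\E[\mu(X)]-\E[\mu(\mc Q)]\big|\le\beta\,\opt\qquad\text{and}\qquad\E[\gap(X)]\le\E[\gap(\mc Q)]+\beta\,\opt .
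\]
With~\eqref{eq:final}, the first inequality gives $(1-40\beta)\opt\le\E[\mu(X)]\le(1+\beta)\opt$. Claims~\ref{cl:pointwise} and~\ref{cl:gap} then give $(1-16\beta)\E[\mu(X^+)]\le(1+25\beta)\opt$. As $\beta\le1/100$, this implies $\E[\mu(X^+)]\le(1+50\beta)\opt$. Finally, $\beta=\epsilon/100$.
\end{proof}

\section{The Local Independence Lemma}\label{sec:local}

\smparagraph{Outline of the proof.} We approximate $\mu$ by the output of a local algorithm. We then expand the probability that this algorithm selects a given edge in terms of probabilities $\Pr[S\subseteq X]$ of small connected sets $S$. Throughout this section, $\tau=\zeta/10$.

\subsection{A Local Matching Algorithm}

The following is a standard use of short augmentations (see, e.g.,~\cite{PS04}).

\begin{claim}\label{cl:alg}
For each $d\ge2$ there is a randomized algorithm that, on any weighted graph $H$ of maximum degree at most $d$, outputs a matching of expected weight at least $(1-2\tau)\mu(H)$. The probability that it outputs an edge $e$ depends only on the edges within distance $T_0=d^{O(1/\tau)}$ of $e$.
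\end{claim}
\begin{proof}
Let $\ell=\lceil2/\tau\rceil$, and let $B$ be the current matching, initially empty. An \emph{augmentation} is a matching $A$ of at most $\ell$ edges outside $B$ that forms a connected graph together with the edges of $B$ touching it. Applying it adds $A$ to $B$ and removes those edges. Its \emph{gain} is the resulting change in weight. Two augmentations \emph{conflict} if their connected graphs share a vertex. Each conflicts with at most $D=d^{O(\ell)}$ others.

In one round, activate each augmentation of positive gain independently with probability $1/(2D)$. Apply the active ones that conflict with no other active one. Each augmentation of positive gain is applied with probability at least $1/(4D)$.

Let $B^*$ be a maximum weight matching. In each component of $B\triangle B^*$ that has $s>\ell$ edges of $B^*$, number those edges cyclically in their order along the component. Delete $\lceil s/\ell\rceil$ of them, spaced $\ell$ apart from a uniformly random start. Each edge is deleted with probability at most $2/\ell\le\tau$. The remaining edges of $B^*\setminus B$ split into augmentations, and each edge of $B\setminus B^*$ touches at most one of these. So the positive gains sum to at least $(1-\tau)\mu(H)-w(B)$.

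Each round therefore shrinks $(1-\tau)\mu(H)-\E[w(B)]$ by a factor $1-1/(4D)$, and $\lceil4D\ln(1/\tau)\rceil$ rounds suffice. The outcome of a round at an edge depends only on the state within distance $O(\ell)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:transfer}}

Let $X\subseteq F$ be $k$-locally independent, with $k$ to be fixed below.

\smparagraph{Step 1: A sum of local functions.} Let $d=\lceil2\Lambda/\tau\rceil$. Obtain $X^-$ from $X$ by deleting all edges at vertices of degree more than $d$. Given $e\in X$, each endpoint of $e$ has at most $\Lambda$ other edges in expectation. By Markov's inequality, $\Pr[e\in X\setminus X^-]\le\tau p_e$.

Let $\phi_e(X)$ be the probability that the algorithm of Claim~\ref{cl:alg} outputs $e$ when run on $X^-$. Since $\E[\mu(X)]\le P(F)$,
\begin{equation}\label{eq:localsum}
\Big|\E[\mu(X)]-\sum_ew_e\E[\phi_e(X)]\Big|\le3\tau P(F).
\end{equation}
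Put $T=T_0+2$. For $e\in X$, let $B_e(X)$ be the set of edges of $X$ having an endpoint within distance $T$ of $e$ in $X$. Then $\phi_e(X)=0$ if $e\notin X$, and otherwise $\phi_e(X)$ is a function of $B_e(X)$.

\smparagraph{Step 2: Large neighborhoods are rare.} Each edge of $B_e(X)\setminus\{e\}$ is the last edge of a trail in $X\setminus\{e\}$ that starts at an endpoint of $e$ and has at most $T+1$ edges. The trail together with $e$ is connected. So if $k\ge T+2$, then
\[
\E\big[|B_e(X)|\;\big|\;e\in X\big]\le N_0:=1+2\sum_{t=1}^{T+1}\Lambda^t .
\]
With $s=\lceil N_0/\tau\rceil$, Markov's inequality gives
\begin{equation}\label{eq:smallballs}
\Big|\E[\phi_e(X)]-\sum_{B:\,|B|\le s}\phi_e(B)\Pr[e\in X,\ B_e(X)=B]\Big|\le\tau p_e .
\end{equation}
Here $B$ ranges over the possible values of $B_e$. These are connected sets containing $e$.

\smparagraph{Step 3: Inclusion--exclusion.} Fix such a $B$ and write $p(B)=\prod_{e'\in B}p_{e'}$. Let $\partial B$ be the set of edges of $F\setminus B$ incident to a vertex within distance $T$ of $e$ in $B$. The event in~\eqref{eq:smallballs} says exactly that $B\subseteq X$ and $X\cap\partial B=\emptyset$. The probabilities of the edges in $\partial B$ sum to at most $\lambda:=2s\Lambda$.

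For each $S\subseteq\partial B$ the set $B\cup S$ is connected. If $k\ge s+m$, then $\Pr[B\cup S\subseteq X]=p(B)p(S)$ whenever $|S|\le m$. By the Bonferroni inequalities, the probability of our event lies between the sums
\[
p(B)\sum_{S\subseteq\partial B,\ |S|\le m-1}(-1)^{|S|}p(S)\qquad\text{and}\qquad p(B)\sum_{S\subseteq\partial B,\ |S|\le m}(-1)^{|S|}p(S).
\]
These sums do not depend on the distribution of $X$, and they differ by at most $p(B)\lambda^m/m!$.

A connected set can be grown from $e$ one edge at a time, so
\[
\sum_{B:\,|B|\le s}p(B)\le p_e\sum_{i<s}\lambda^i\le p_e\lambda^s .
\]
Choose $m=\poly(s,\Lambda,1/\tau)$ such that $\lambda^{s+m}/m!\le\tau$, and set $k=s+m$, which exceeds $T+2$. The sums in~\eqref{eq:smallballs} for $X$ and for $X'$ then differ by at most $\tau p_e$. Hence $|\E[\phi_e(X)]-\E[\phi_e(X')]|\le3\tau p_e$. With~\eqref{eq:localsum},
\[
\big|\E[\mu(X)]-\E[\mu(X')]\big|\le9\tau P(F)\le\zeta P(F).
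\]
The bound on $k$ follows from $T=d^{O(1/\tau)}$ and $s\le(2\Lambda)^{O(T)}/\tau$. \qed

\section{The Order of Independence Must Grow}\label{sec:lower}

No fixed $k$ works for all $\epsilon$, even with the classical benchmark. The example adapts the Ruzsa--Szemer\'edi instances of~\cite{AKL16,BBD22} by hiding the special matching in parities.

\begin{theorem}\label{thm:lower}
For all $k,d\ge1$ there are an unweighted bipartite graph $G$ and a $k$-wise independent subgraph $\mc H$ of $G$, with all marginals equal to $1/2$, such that every $Q\subseteq G$ of maximum degree at most $d$ has
\[
\E[\mu(Q\cap\mc H)]\le(1-4^{-k}/16)\,\E[\mu(\mc H)].
\]
\end{theorem}
\begin{proof}
Take the hypercube $\{0,1\}^m$ with $m=2d$, and put $N=2^m$. For $i\in[m]$ and $b\in\{0,1\}$, the vertices with $\sum_{l\ne i}x_l\equiv b\pmod 2$ induce a matching of size $N/4$. These $2m$ induced matchings partition the edges of the cube. To form $G$, attach $k+1$ pendant edges to each vertex.

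Choose one of the $2m$ matchings, $I$, uniformly at random. Keep each cube edge independently with probability $1/2$. Independently at each vertex $v$, keep a uniformly random set of its pendant edges, of even size if $v\in V(I)$ and of odd size otherwise. Given $I$, any $k$ edges are independent and each is kept with probability $1/2$. So $\mc H$ is $k$-wise independent.

Call a cube vertex \emph{bare} if none of its pendant edges is kept. Only vertices of $V(I)$ can be bare, and each of them is bare with probability $2^{-k}$. We may add all pendant edges to $Q$. In both $\mc H$ and $Q\cap\mc H$, some maximum matching uses a pendant edge at every cube vertex that is not bare. Since $I$ is induced, $\mu(\mc H)-\mu(Q\cap\mc H)$ equals the number of kept edges of $I\setminus Q$ with two bare endpoints.

At least half of the cube edges lie outside $Q$, so $\E|I\setminus Q|\ge N/8$. The expected difference is therefore at least $4^{-k}N/16$, while $\mu(\mc H)\le N$.
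\end{proof}

\end{document}
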